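# Zariski equisingularity implies bi-Lipschitz triviality in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex hypersurface which is Zariski equisingular along a submanifold, for generic or for generic linear projections, is bi-Lipschitz trivial along it. The trivialization is obtained by integrating Lipschitz vector fields. This was known only in codimensions one and two. We also show that a singularity of dimensionality type σ is bi-Lipschitz equivalent to the product of a σ-dimensional hypersurface and a smooth germ. An example shows that the converse of the main theorem fails in codimension three, and that level sets of the dimensionality type can be singular.

## 1. Introduction

García Ramírez [GR] proved that sets definable in power bounded T-convex fields admit Halupczok's t-stratifications [H], and deduced Whitney regularity for the induced real stratifications. A t-stratification makes a set translation invariant on valuative balls, up to a *risometry*: a bijection that changes each difference a−b by a relatively infinitesimal amount. In the same setting, Halupczok and Yin [HY] constructed Lipschitz stratifications in the sense of Mostowski [M].

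These existence theorems involve arbitrary choices, and they do not say whether a *given* family is trivial. The riso-stratification [BH] is canonical, but it takes triviality as its definition. One would like a canonical condition on the equation that forces metric triviality. The classical candidate is Zariski equisingularity, and we prove that it does so.

### Definitions

A *hypersurface* is a reduced complex analytic hypersurface germ $X\subset(\mathbb C^n,0)$, possibly empty. A *projection* for $X$ is a holomorphic submersion germ $\pi:(\mathbb C^n,0)\to(\mathbb C^{n-1},0)$ that is finite on $X$. Its *direction* is $\ker d\pi(0)$, and $\Delta_\pi$ denotes its reduced discriminant.

Zariski's *dimensionality type* is given by
$$\operatorname{dt}(\emptyset)=-1,\qquad \operatorname{dt}(X)=1+\operatorname{dt}(\Delta_\pi)\quad\text{for general }\pi .$$
Here "general" means that a finite jet of $\pi$ lies in a nonempty Zariski open set depending on $X$. By [Z, Proposition 5.3], $\operatorname{dt}(\Delta_\pi)$ is constant on such a set; see [L, §3] and [PP3, §2]. We write $\operatorname{dt}(X,x)$ for the type of the germ at $x$.

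Let $T\subset X$ be a submanifold germ of positive dimension. Then $X$ is *Zariski equisingular* along $T$ if $\operatorname{dt}(X,\cdot)$ is constant on $T$. There are also recursive variants. These ask that $\Delta_\pi$ be equisingular along $\pi(T)$ for general $\pi$, or for general linear $\pi$, or, in a family, for general (linear) $\pi$ preserving the parameters. Beyond families of surfaces, it is open whether the linear and nonlinear notions agree [PP4]. All the recursive variants are special cases of the following.

**Definition.** $X$ is *densely equisingular* along $T$ if $X$ is smooth, or if there is a set of projections $\pi$ such that:

- each $\pi$ is immersive on $T$, satisfies $\pi(T)\subset\Delta_\pi$, and has $\Delta_\pi$ densely equisingular along $\pi(T)$;
- their directions have Zariski dense image in $\mathbb P(\mathbb C^n/T_0T)$.

### Previous results

In arbitrary codimension, generic Zariski equisingularity was known to imply topological triviality (Varchenko [V]), Whitney's conditions (Speder [S]), and arc-wise analytic triviality (Parusiński–Păunescu [PP1]).

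Bi-Lipschitz triviality was known when $T$ has codimension one in $X$ (Pham–Teissier [PT]) or codimension two (Parusiński–Păunescu [PP2], proving a conjecture of Henry and Mostowski). For families of normal surfaces in $\mathbb C^3$, Neumann and Pichon [NP] announced both this implication and its converse.

### New results

**Theorem A.** *Let $X=\{F=0\}$, with $F$ reduced. Suppose that $X$ is Zariski equisingular along $T$, or more generally densely equisingular along $T$. Choose any holomorphic coordinates $(x,t)$ with $T=\{x=0\}$, and put $X_0=X\cap\{t=0\}$. Then there is a bi-Lipschitz homeomorphism germ $\Phi(x,t)=(\Phi_t(x),t)$ of $(\mathbb C^n,0)$, obtained by integrating Lipschitz vector fields, such that*
$$\Phi(X_0\times T)=X,\qquad \Phi_0=\mathrm{id},\qquad \Phi_t(0)=0,\qquad |F(\Phi(x,t))|\asymp|F(x,0)|.$$
*The Lipschitz constant of $\Phi-\mathrm{id}$ on the ball of radius $r$ is $O(r)$. If $F$ has real coefficients, $\Phi$ can be chosen to preserve $\mathbb R^n$.*

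The $O(r)$ estimate shows that, in an ultrapower as in [GR, §4.3], $\Phi$ is a risometry of the infinitesimal neighbourhood of $0$ which makes $X$ translation invariant along $T$.

**Theorem B.** *A nonempty hypersurface $X\subset(\mathbb C^n,0)$ of dimensionality type $\sigma$ is ambient bi-Lipschitz equivalent to $Y\times\mathbb C^{n-1-\sigma}$, where the hypersurface $Y\subset(\mathbb C^{\sigma+1},0)$ is a linear section of $X$.*

**Theorem C.** *Let $f$ be a nonzero polynomial on $\mathbb C^j$ with $f(0)=0$. There is an algebraic hypersurface $X\subset\mathbb C^4\times\mathbb C^{2+j}$ containing $T=\{0\}\times\mathbb C^{2+j}$ with the following properties near $0$.*

1. *The conclusion of Theorem A holds in the given coordinates, but $X$ is not densely equisingular along $T$.*
2. *The dimensionality type equals $5$ on $Z=\{(t_1,t_2,s)\in T: t_1=t_2=f(s)=0\}$, equals $3$ on $T\setminus Z$, and is at most $2$ off $T$.*

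The set $Z$ has codimension $6$ in $X$ and may be singular. Part 2 therefore contradicts the statement that $\{\operatorname{dt}=\sigma\}$ is smooth of codimension $\sigma$, which is quoted from [Z] in [L, §3] and [PP3, §2]. We do not use that statement. Theorem A applies to the strata of any stratification on whose strata $\operatorname{dt}$ is constant.

We do not claim that $\Phi$ is subanalytic. Nor do we verify Mostowski's conditions for an explicit stratification, as [PP2] does in codimension two.

### Method

As in [M], we lift vector fields from the discriminant. The lift need not satisfy a uniform Lipschitz estimate near the polar set. We show that it does satisfy one at any bounded number of points, provided the projection is generic for those points. The new step is to pass from boundedly many points to all points by the following theorem, whose affine case is due to Shvartsman.

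**Finiteness theorem** (Fefferman–Shvartsman [FS]). *There are constants $N$ and $\gamma$, depending only on $n$, with the following property. Let $M$ be a metric space, and let $K(x)\subset\mathbb R^{2n}$ be nonempty, compact and convex for each $x\in M$. Suppose that on every subset of $M$ with at most $N$ points there is a $\lambda$-Lipschitz map $v$ with $v(x)\in K(x)$. Then there is a $\gamma\lambda$-Lipschitz such map on $M$.*

**Conventions.** A *field* is a map $v$ with values in $\mathbb C^n$, and $vf=df(v)$ for holomorphic $f$. It is *tangent to $X$* if $v(x)\in T_xX$ at every regular point of $X$. The letters $C,c$ denote positive constants that may change from line to line.

## 2. Tangent Lipschitz fields are logarithmic

**Proposition 1.** *Let $Y\subset(\mathbb C^m,0)$ be a hypersurface. Let $Q(y,\lambda)$ be a monic polynomial in $\lambda$ with holomorphic coefficients. Suppose that near each point outside $Y$ it splits as $\prod_{i=1}^p(\lambda-u_i(y))$, with the $u_i$ holomorphic and nowhere zero. If $w$ is a Lipschitz field tangent to $Y$, then*
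$$|wu_i|\le C|u_i|\quad\text{outside }Y,\text{ near }0.$$

*Proof.* We may assume $Y\ne\emptyset$. Call a function *steady* on a set if it vanishes identically there, or if its modulus varies by at most a bounded factor.

If the coefficients of a monic polynomial of bounded degree are steady on a connected set, then so is each continuous nowhere zero root $u$. Indeed, at a root the two largest terms of the polynomial are comparable. Hence $\log|u|$ stays within bounded distance of a set of bounded cardinality, and its range is connected.

**Step 1.** We show that
$$|du_i/u_i|\le C/\operatorname{dist}(y,Y).\tag{1}$$
Choose a basis of unit vectors $e$ such that no nonzero coefficient of $Q$ vanishes identically on $\mathbb Ce$. By Weierstrass preparation, on each line $s\mapsto y+se$ near $0$, every nonzero coefficient is a steady function times a monic polynomial in $s$ of bounded degree.

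Put $r=\operatorname{dist}(y,Y)$. Choose a circle $|s|=r'$, with $r/4\le r'\le r/2$, at distance at least $cr$ from the roots of these polynomials. The coefficients of $Q$ are steady on this circle, so $u_i$ is too. The function $\log|u_i(y+se)|$ is harmonic for $|s|<r$ and has bounded oscillation on the circle. Its gradient at $0$ is therefore at most $C/r$. This proves (1).

**Step 2.** Suppose the proposition fails. Then $|wu_i/u_i|(y_k)\to\infty$ for some points $y_k\to0$ outside $Y$ and some branches $u_i$. We choose a good line through each $y_k$.

Let $D$ be a reduced equation of $Y$, and take the last coordinate axis outside the tangent cone of $Y$. For small $\eta\in\mathbb C^{m-1}$, write
$$D(y+s(\eta,1))=\text{unit}\cdot G(y,\eta,s),$$
where $G$ is a Weierstrass polynomial in $s$ of degree $d=\operatorname{mult}_0Y$. We have $G(0,\eta,s)=s^d$, and the discriminant of $G$ is not identically zero.

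Let $H=\sum_\alpha H_\alpha(y)\eta^\alpha$ be this discriminant or a nonzero coefficient of $G$. After moving the $y_k$ slightly, we may assume $H(y_k,\cdot)\not\equiv0$. Finitely many $H_\alpha$, say those with $\alpha\in A$, generate the ideal of all of them. By Krull's intersection theorem, $H=\sum_{\alpha\in A}H_\alpha B_\alpha$ with $B_\alpha(y,\eta)$ holomorphic. Thus the functions
$$H(y_k,\cdot)\big/\max_{\alpha\in A}|H_\alpha(y_k)|$$
are uniformly bounded near $0$, and a subsequence converges to a nonzero holomorphic function.

Do this for each $H$, and choose a closed ball, with centre $\eta_0$, on which none of the limits vanishes. For large $k$, the roots $s_j(\eta)$ of $G(y_k,\eta,\cdot)$ are then distinct, nonzero, holomorphic and steady on that ball. Hence $|ds_j|\le C|s_j|$ on the ball of half the radius. All constants are independent of $k$.

Fix a large $k$, and put
$$y=y_k,\quad e=(\eta_0,1),\quad s_j=s_j(\eta_0),\quad \Sigma=\{0,s_1,\dots,s_d\},\quad \delta(s)=\operatorname{dist}(s,\Sigma).$$
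The line $y+\mathbb Ce$ meets $Y$ transversally at regular points. For a small fixed $\rho$, the set $\Sigma$ lies in $|s|<\rho/2$, and
$$\operatorname{dist}(y+se,Y)\ge c\,\delta(s)\qquad(|s|\le\rho).\tag{2}$$
To see (2), let $\zeta\in Y$ be at distance $r$ from $y+se$. If $r\ge c|s|$, there is nothing to prove. Otherwise $\zeta=y+s'(\eta',1)$, with $|s'-s|\le r$ and $|\eta'-\eta_0|\le Cr/|s|$. Then $s'=s_j(\eta')$ for some $j$. The bound on $ds_j$ gives $|s'-s_j|\le Cr$, so $\delta(s)\le Cr$.

**Step 3.** We interpolate $w$ along the line by Whitney's formula (see [W], [PP1]). For $a\in\Sigma$ put $w_a=w(y+ae)$, and define
$$\theta_a(s)=\frac{|s-a|^{-2}}{\sum_{b\in\Sigma}|s-b|^{-2}},\qquad W=\sum_{a\in\Sigma}\theta_aw_a .$$
The map $W$ is smooth, $|W|\le C$, and $W(a)=w_a$. Differentiation gives
$$dW=\sum_{a,b}\theta_a\theta_b\,(w_a-w_b)\;d\log\frac{|s-b|}{|s-a|}.$$
The last differential has norm $|a-b|/(|s-a||s-b|)$. Also $\theta_a\le\delta^2/|s-a|^2$ and $|w_a-w_b|\le C|a-b|$. It follows that
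$$\frac{|dW|}{\delta}\le Ch,\qquad h(s):=\sum_{a\ne b}\frac{|a-b|^2}{(|a-b|+|s-a|)^3}.\tag{3}$$
Rescaling each summand by $|a-b|$ shows that
$$\sup_{s'\in\mathbb C}\int_{\mathbb C}\frac{h(s)}{|s-s'|}\,dA(s)\le C.\tag{4}$$

**Step 4.** On the disc $|s|\le\rho$ minus the points $s_j$, consider the multivalued functions
$$\psi_i(s)=(du_i/u_i)_{y+se}\bigl(W(s)\bigr).$$

They are bounded near each $s_j$. Indeed, in local coordinates with $Y=\{x_m=0\}$, each $u_i$ is a power of $x_m^{1/p!}$ times a unit in $x_1,\dots,x_{m-1},x_m^{1/p!}$. So $du_i/u_i$ is a combination of $dx_1,\dots,dx_{m-1},dx_m/x_m$ with bounded coefficients. Along the line, $x_m$ has a simple zero at $s_j$, while $dx_m(W)$ is smooth and vanishes there.

Thus $M=\sup_{i,s}|\psi_i(s)|$ is finite. By (1)–(3), we have $|\bar\partial\psi_i|\le Ch$, and $|\psi_i|\le C$ on $|s|=\rho$.

For $1\le\nu\le p$, the power sum $\Psi_\nu=\sum_i\psi_i^\nu$ is single-valued and bounded, and $|\bar\partial\Psi_\nu|\le CM^{\nu-1}h$. By (4), the Cauchy transform of $\bar\partial\Psi_\nu$ over the disc is at most $CM^{\nu-1}$. Subtracting it from $\Psi_\nu$ leaves a bounded function that is holomorphic off the $s_j$, hence on the whole disc. The maximum principle gives
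$$|\Psi_\nu|\le C(1+M)^{\nu-1}.$$
By Newton's identities, $\max_i|\psi_i|\le C\max_\nu|\Psi_\nu|^{1/\nu}$. Therefore $M\le C(1+M)^{1-1/p}$, and $M$ is bounded independently of $k$. Since $\psi_i(0)=(wu_i/u_i)(y_k)$, this is a contradiction. ∎

Taking $Q=\lambda-D$ and applying Gronwall's inequality gives the following.

**Corollary 2.** *Along the local flow of a Lipschitz field tangent to $Y=\{D=0\}$, the function $|D|$ changes by at most a bounded factor. In particular, the flow preserves $Y$ and its complement.*

## 3. Lifting a field from the discriminant

Fix a projection $\pi$ for a singular hypersurface $X$, and a Lipschitz field $w$ tangent to $\Delta=\Delta_\pi$. Choose coordinates $(y,z)$ with $\pi(y,z)=y$. Then $X$ has a reduced Weierstrass equation $\prod_{a=1}^d(z-g_a(y))=0$. Proposition 1, applied to the differences of the roots, gives
$$|wg_a-wg_b|\le C|g_a-g_b|\quad\text{outside }\Delta.\tag{5}$$

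Suppose that the boundary of a disc in the $z$-plane contains no root $g_a(y)$ for $y$ in a ball $B$. The roots inside the disc, if there are any, form a *cluster* over $B$. Its mean, counted with multiplicity, is holomorphic on $B$, and its diameter is continuous.

Let $\mathcal C'\subset\mathcal C$ be clusters with means $m'$ and $m$. Averaging (5), and extending over $\Delta$ by continuity, gives
$$|wm'-wm|\le C\operatorname{diam}\mathcal C.\tag{6}$$

For $x=(y,z)\in X$, let $\mathcal C_x$ be the cluster, defined near $y$, of the roots that equal $z$ at $y$. Let $m_x$ be its mean. The *lift* of $w$ is the field on $X$ given by
$$V(x)=\bigl(w(y),(wm_x)(y)\bigr).$$

**Lemma 3.** *The lift $V$ is continuous and tangent to $X$. If $T\subset X$ is a submanifold on which $\pi$ is immersive, and $w$ is tangent to $\pi(T)$, then $V$ is tangent to $T$.*

*Proof.* For $x'$ near $x$ we have $\mathcal C_{x'}\subset\mathcal C_x$, and the diameter of $\mathcal C_x$ over $\pi(x')$ tends to $0$ as $x'\to x$. So (6) gives continuity. Tangency to $X$ holds by definition on the dense set $X\setminus\pi^{-1}(\Delta)$, hence at all regular points.

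Now let $x\in T$, and let $y(s)\in\pi(T)$ be the trajectory of $w$ starting at $\pi(x)$. Nearby trajectories that start outside $\Delta$ stay outside it. Along them, by (5), $\operatorname{diam}\mathcal C_x$ grows by at most a factor $e^{C|s|}$. By continuity the same holds along $y(s)$, where the diameter therefore stays zero. So the point of $T$ over $y(s)$ is $(y(s),m_x(y(s)))$. Its derivative at $s=0$ is $V(x)$. ∎

Call $R>0$ *free* at $x=(y,z)\in X$ if no root satisfies $R/2<|g_a(y)-z|<2R$. By the pigeonhole principle, every interval $[r,4^dr]$ contains a free radius.

For $0<\varepsilon\le1$, call $x$ *$\varepsilon$-regular* if, for every free $R\le\varepsilon$,
$$X\cap\{(y',z'):|y'-y|<\varepsilon R,\ |z'-z|=R\}=\emptyset .$$

**Lemma 4.** *For each $\varepsilon$ there are a constant $C$ and a neighbourhood of $0$ in $X$ in which*
$$|V(x')-V(x)|\le C|x'-x|\quad\text{whenever }x\text{ is }\varepsilon\text{-regular}.$$

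*Proof.* Let $x=(y,z)$ be $\varepsilon$-regular. For each free $R\le\varepsilon$, the disc of radius $R$ about $z$ defines a cluster $\mathcal C_R$ over $B(y,\varepsilon R)$. Let $m_R$ be its mean. We claim that
$$|(wm_R)(y')-(wm_R)(y)|\le C|y'-y|\qquad(|y'-y|\le\varepsilon R/2).\tag{7}$$

We use descending induction on the number of roots in $\mathcal C_R$, so there are at most $d$ steps. If $\mathcal C_R$ contains all the roots, then $m_R$ is a fixed holomorphic function near $0$, and (7) is clear.

Otherwise, let $r\ge2R$ be the distance from $z$ to the nearest root over $y$ outside $\mathcal C_R$. Then $r/2$ is free, and $\mathcal C_{r/2}$ extends $\mathcal C_R$ to the ball $B(y,\varepsilon r/2)$. Choose a free $R'\in[2r,2\cdot4^dr]$. For $x$ near $0$ we have $R'\le\varepsilon$. The cluster $\mathcal C_{R'}$ is strictly larger than $\mathcal C_R$, so it satisfies (7).

Put $f=m_{r/2}-m_{R'}$. On $B(y,\varepsilon r/2)$ we have $|f|\le Cr$, and $|wf|\le Cr$ by (6). On $B(y,\varepsilon r/3)$, Cauchy's estimate gives $|df|\le C$. There, the *holomorphic* function $\varphi(y')=df_{y'}(w(y))$ satisfies
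$$|\varphi(y')-(wf)(y')|\le C|y'-y|,\qquad\text{and hence}\qquad|\varphi|\le Cr.$$
The Schwarz lemma gives $|\varphi(y')-\varphi(y)|\le C|y'-y|$. So $wf$ satisfies the same estimate. Adding (7) for $R'$ proves (7) for $R$.

Now let $x'=(y',z')\in X$ and $\delta=|x'-x|>0$. Choose a free $R$ between $2\delta/\varepsilon$ and $2\cdot4^d\delta/\varepsilon$. Then $|y'-y|\le\varepsilon R/2$, and both $\mathcal C_x$ and $\mathcal C_{x'}$ lie in $\mathcal C_R$. By (6), the last components of $V(x)$ and $V(x')$ are within $CR\le C\delta$ of $(wm_R)(y)$ and $(wm_R)(y')$ respectively. Now apply (7). ∎

Since $V$ is bounded, this estimate persists under a holomorphic change of coordinates.

## 4. The lifting theorem

Let $X=\{F=0\}$ be singular of multiplicity $\nu$, in fixed coordinates. We study the limits of $X$ in small balls around a moving point. These are the archimedean counterparts of the reductions of $X$ on valuative balls.

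For a sequence $x_k\to0$ in $X$, write $F(x_k+\zeta)=\sum_jF_{k,j}(\zeta)$, with $F_{k,j}$ homogeneous of degree $j$. Call the sequence *prepared* if, for each $j\le\nu$, either all $F_{k,j}$ vanish or $F_{k,j}/\|F_{k,j}\|$ converges to a form $P_j$. Every sequence has a prepared subsequence.

Let $(x_k)$ be prepared. The norms $\|F_{k,\nu}\|$ are bounded below for large $k$. So for any $k_i\to\infty$ and $R_i\to0^+$, a subsequence of
$$\frac{F(x_{k_i}+R_i\zeta)}{\max_{j\le\nu}\|F_{k_i,j}\|R_i^j}\tag{8}$$
converges locally uniformly to a nonzero polynomial $P=\sum_{j\le\nu}\lambda_jP_j$. We call $P$ a *limit polynomial*.

Let $U(x_\bullet)$ be the set of $e\in\mathbb C^n$ such that $P_j(e)\ne0$ for every $j$ that has $\lambda_j\neq0$ in some limit polynomial. This is a nonempty Zariski open cone.

**Lemma 5.** *Let $(x_k)$ be prepared.*

*(a) If the direction of a projection $\pi$ is spanned by a vector of $U(x_\bullet)$, then there is $\varepsilon$ such that $x_k$ is $\varepsilon$-regular for all large $k$.*

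*(b) If $V$ is a lift as in Section 3, for any projection, then $U(x_\bullet)$ is invariant under translation by $\mathbb CV(0)$.*

*Proof.* (a) Write $x_k=(y_k,z_k)$ in coordinates adapted to $\pi$. If (a) fails, there are $k_i\to\infty$, free radii $R_i\to0$, and points
$$(y_{k_i}+R_i\eta_i,\ z_{k_i}+R_is_i)\in X,\qquad \eta_i\to0,\quad|s_i|=1.$$
In the rescaled coordinates $(\eta,s)$, a subsequence of the functions (8) converges to $P\circ A$. Here $P$ is a limit polynomial, and $A$ is the derivative at $0$ of the coordinate change.

The vector $e=A(0,1)$ spans the direction of $\pi$, so $P(se)=\sum\lambda_jP_j(e)s^j$ is not identically zero. By freeness and Hurwitz's theorem, it has no zero in $1/2<|s|<2$. But it vanishes at a limit point of the $s_i$, a contradiction.

(b) Put $\xi=V(0)$. Let $P$ be a limit polynomial, and suppose $P(\zeta)=0$. By Hurwitz's theorem there are $\zeta_i\to\zeta$ with $x_{k_i}+R_i\zeta_i\in X$. We may take these points outside $\pi^{-1}(\Delta)$.

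The trajectories of $w$ through their images avoid $\Delta$, so they lift to curves in $X$ with velocity $V$. Since $V$ is continuous, after time $R_is$ these curves reach $x_{k_i}+R_i(\zeta+s\xi+o(1))$. Hence $P(\zeta+s\xi)=0$ for all real $s$, and so for all complex $s$.

Thus on each line parallel to $\xi$, the polynomial $P$ either vanishes identically or has no zero. In both cases it is constant on the line. So $\partial_\xi P=0$, and $\partial_\xi P_j=0$ whenever $\lambda_j\ne0$. ∎

Let $T$ be empty, or a submanifold germ of $X$ of positive dimension. Define the complex vector space
$$L(X,T)=\{v(0): v\text{ is a Lipschitz field near }0,\text{ tangent to }X\text{ and to }T\}.$$

**Theorem 6.** *Let $X$ be singular. There is a nonempty Zariski open cone $U\subset\mathbb C^n$ such that*
$$L(\Delta_\pi,\pi(T))\subset d\pi(0)\bigl(L(X,T)\bigr)$$
*for every projection $\pi$ that is immersive on $T$ and has its direction in $U$. The cone $U$ is invariant under translation by $\mathbb CV(0)$ for every lift $V$.*

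*Proof.* Put $A(x)=T_xT$ for $x\in T$, and $A(x)=T_xX$ for $x\in X_{\rm reg}\setminus T$. Let $N$ be the constant of the finiteness theorem.

A *test* $\mathbf x$ consists of $N$ prepared sequences $(x_k^1),\dots,(x_k^N)$ in $(X_{\rm reg}\cup T)\setminus\{0\}$. Let $\Lambda(\mathbf x)$ be the set of $\xi\in\mathbb C^n$ with the following property: for some $C$ and all large $k$, there is a $C$-Lipschitz map $v$ on $\{0,x_k^1,\dots,x_k^N\}$ with
$$v(0)=\xi,\qquad v(x_k^i)\in A(x_k^i).$$
This is a linear subspace of $\mathbb C^n$. We claim that
$$\bigcap_{\mathbf x}\Lambda(\mathbf x)\subset L(X,T).\tag{9}$$

Let $\xi\notin L(X,T)$. On $M_k=\{0\}\cup\{x\in X_{\rm reg}\cup T:|x|<1/k\}$, put
$$K(0)=\{\xi\},\qquad K(x)=\{u\in A(x):|u|\le|\xi|+1\}\quad(x\neq0).$$
There is no Lipschitz selection of $K$ on $M_k$. Such a selection would extend coordinatewise to a Lipschitz field near $0$, tangent to $X$ and to $T$ (at $0$ by continuity), with value $\xi$ at $0$.

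By the finiteness theorem, some $S_k\subset M_k$ with at most $N$ points carries no $k$-Lipschitz selection. Any $k$-Lipschitz map on $S_k\cup\{0\}$ with value $\xi$ at $0$ is automatically bounded by $|\xi|+1$. List the nonzero points of $S_k$, with repetitions, as an $N$-tuple, and pass to a prepared subsequence. This gives a test with $\xi\notin\Lambda(\mathbf x)$, and proves (9).

An intersection of subspaces of $\mathbb C^n$ equals the intersection of finitely many of them. So finitely many tests suffice in (9). Let $U$ be the intersection of the cones $U(x_\bullet)$ over the finitely many sequences in these tests. The invariance of $U$ follows from Lemma 5(b).

Let $\pi$ be as in the statement. Let $w$ be a Lipschitz field tangent to $\Delta_\pi$ and $\pi(T)$, and let $V$ be its lift. By Lemma 3, $V(x)\in A(x)$. By Lemmas 5(a) and 4, for each chosen test, $V$ is Lipschitz on $\{0,x_k^1,\dots,x_k^N\}$ uniformly for large $k$. Hence $V(0)\in L(X,T)$ by (9), and $d\pi(0)V(0)=w(0)$. ∎

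## 5. Proofs of Theorems A and B

**Lemma 7.** *If $\operatorname{dt}(X,\cdot)$ is constant on $T$, then $X$ is densely equisingular along $T$.*

*Proof.* In the Fréchet space of entire maps $\mathbb C^n\to\mathbb C^{n-1}$, those that are general for $X$ at a given point form a dense open set. By Baire's theorem, those that are general at every point of a given countable set are dense.

If $X'\subset X$ are hypersurfaces, then $\operatorname{dt}X'\le\operatorname{dt}X$. This follows by induction on $n$, since the discriminant of $X'$ is contained in that of $X$. Consequently, if $\pi$ is general at $0$ and at a point $x\in X$ sufficiently near $0$, then
$$\operatorname{dt}(X,x)\le1+\operatorname{dt}(\Delta_\pi,\pi(x)),\tag{10}$$
with equality at $x=0$. Given a sequence $x_k\to0$, choose $\pi$ general at $0$ and at all the $x_k$. Then (10) and induction show that $\operatorname{dt}$ is upper semicontinuous in the Euclidean topology.

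Now let $\operatorname{dt}=\sigma$ on $T$. If $\sigma=0$, then $X$ is smooth. Otherwise take $\pi$ immersive on $T$ and general on a countable dense subset of $T$ containing $0$. The directions of such $\pi$ are dense. By (10), $\operatorname{dt}(\Delta_\pi,\cdot)\ge\sigma-1$ on a dense subset of $\pi(T)$ near $0$, with equality at $0$. By semicontinuity it equals $\sigma-1\ge0$ on the whole germ $\pi(T)$. In particular $\pi(T)\subset\Delta_\pi$, and induction finishes the proof. ∎

**Proof of Theorem A.** By Lemma 7 we may assume dense equisingularity. We show by induction on $n$ that $L(X,T)=T_0T$. This is clear if $X$ is smooth.

Let $X$ be singular, and let $\Pi$ be a set of projections as in the definition. By induction, $L(\Delta_\pi,\pi(T))=T_0\pi(T)$ for every $\pi\in\Pi$. Applying Lemma 3 to one such $\pi$ shows that every vector of $T_0T$ is the value at $0$ of a lift.

The cone $U$ of Theorem 6 is therefore invariant under $T_0T$. By density, it contains the direction of some $\pi\in\Pi$. Theorem 6 then gives $\dim L(X,T)\ge\dim T$, so $L(X,T)=T_0T$.

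Put $l=\dim T$. Choose Lipschitz fields $v_1,\dots,v_l$, tangent to $X$ and $T$, with $v_j(0)=\partial/\partial t_j$. Multiplying by the inverse of the Lipschitz matrix $(dt_i(v_j))$, we arrange that $dt_i(v_j)=\delta_{ij}$. If $F$ is real, replace $v_j(a)$ by $\frac12\bigl(v_j(a)+\overline{v_j(\bar a)}\bigr)$.

Define $\Phi(x,t)$ by starting at $(x,0)$ and following the flows of $v_1,iv_1,\dots,v_l,iv_l$ for the times $\operatorname{Re}t_1,\operatorname{Im}t_1,\dots,\operatorname{Re}t_l,\operatorname{Im}t_l$. This map is Lipschitz, and reversing the flows gives a Lipschitz inverse. It preserves $t$, and it fixes $T$ and $\{t=0\}$ pointwise. In the real case it preserves $\mathbb R^n$. Corollary 2 gives $|F\circ\Phi|\asymp|F(x,0)|$, and hence $\Phi(X_0\times T)=X$.

Finally, the flow $\phi$ of a Lipschitz field $v$ satisfies
$$\phi_\tau(a)-a-\tau v(0)=\int_0^\tau\bigl(v(\phi_s(a))-v(0)\bigr)\,ds .$$
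For $|a|,|\tau|\le r$, the right side is $O(r)$-Lipschitz in $(a,\tau)$. Composing the $2l$ flows gives the estimate for $\Phi-\mathrm{id}$. ∎

**Proof of Theorem B.** We claim that $\dim L(X,\emptyset)\ge n-1-\sigma$. This is clear if $X$ is smooth. Otherwise choose a general $\pi$ with direction in the cone of Theorem 6. By induction,
$$\dim L(X,\emptyset)\ge\dim L(\Delta_\pi,\emptyset)\ge(n-2)-(\sigma-1).$$
Choose linear coordinates $(x,t)\in\mathbb C^{\sigma+1}\times\mathbb C^{n-1-\sigma}$ with $\{x=0\}\subset L(X,\emptyset)$. The same flow construction gives a bi-Lipschitz $\Phi$ with $|F\circ\Phi|\asymp|F(x,0)|$. Take $Y=\{F(x,0)=0\}$. ∎

## 6. Proof of Theorem C

The example is a family of arrangements of eight lines in a plane. Four of the nodes form a trapezoid whose parallel sides rotate. A generic projection detects that these sides are parallel, whereas Lipschitz geometry does not.

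### 6.1. The configuration

Let $H$ be the space of quadratic forms spanned by $p_1^2$ and $p_2^2$. Take distinct numbers $m_1,\dots,m_8$ and forms $h_1,\dots,h_8\in H$. For $a\ne b$, let $\ell_{ab}:\mathbb C\to H$ be the affine map with $\ell_{ab}(m_a)=h_a$ and $\ell_{ab}(m_b)=h_b$. For distinct indices, put
$$D_{abc}=\ell_{ab}(m_c)-h_c,\qquad E_{ab|cd}=\ell_{ab}-\ell_{cd}.$$
Up to a nonzero scalar, $D_{abc}$ depends only on $\{a,b,c\}$. Note that $E_{ab|cd}(m_c)=D_{abc}$, and that $\ell_{ab}(\mu)-\ell_{ac}(\mu)$ is a nonzero multiple of $D_{abc}$ for $\mu\ne m_a$.

We choose a general configuration subject to the one relation
$$E_{56|78}=2E_{12|34}.\tag{11}$$
These configurations form an irreducible family. It is parametrized by the $m_a$ and three affine maps $\alpha,\beta,\gamma$, through
$$(\ell_{12},\ell_{34},\ell_{56},\ell_{78})=(\alpha,\ \alpha+\beta,\ \alpha+\gamma,\ \alpha+\gamma+2\beta).$$

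**Lemma 8.** *For all but finitely many $\mu$, the forms $D_{abc}$ (one for each triple) and $E_{ab|cd}(\mu)$ (one for each unordered pair of disjoint pairs) are nondegenerate. They are pairwise nonproportional, except for (11). Each map $\mu\mapsto[E_{ab|cd}(\mu)]\in\mathbb P(H)$ is nonconstant.*

*Proof.* Write $a^*$ for the partner of $a$ in the matching $12,34,56,78$. Relation (11) reads $\sum_aL_a(\mu)h_a\equiv0$, where $L_a$ is an affine function vanishing only at $m_{a^*}$. Any two $L_a$ are linearly independent, so any six of the $h_a$ can be prescribed freely.

Hence the $D_{abc}$ are nondegenerate and pairwise nonproportional. The map $[E_{ab|cd}]$ takes the values $[D_{abc}]$ and $[D_{abd}]$, so it is nonconstant.

It remains to exclude an identity $[E_A]\equiv[E_{A'}]$, other than (11), that holds on the whole family. Write $A=ab|cd$. There are three cases.

- *The index sets are equal.* Say $A'=ac|bd$. The values at $m_c$ are $[D_{abc}]\ne[D_{bcd}]$.
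- *The index sets differ, and their union has at most six elements.* Say $a$ does not occur in $A'$. Varying $h_a$, with the other forms in this union fixed, changes $[E_A(m_c)]$ but not $E_{A'}$.
- *The index sets share at most one element.* Each pair of $A$ then contains an index not in $A'$. Say this is $a$, in the pair $ab$. If $b\ne a^*$, name $c$ so that $c\ne a^*$. Slide the point $(m_a,h_a)$ along the graph of $\ell_{aa^*}$ towards $(m_{a^*},h_{a^*})$. This preserves (11) and $E_{A'}$, while $[D_{abc}]$ tends to the different point $[D_{a^*bc}]$. So all pairs in $A$, and likewise in $A'$, belong to the matching. Apart from (11), this leaves the comparisons of $\gamma$ with $\gamma+\beta$, and of $\gamma+2\beta$ with $\gamma-\beta$. Neither pair is proportional in general. ∎

Use coordinates $(p,q,t)\in\mathbb C^2\times\mathbb C^2\times\mathbb C^{2+j}$, with $t=(t_1,t_2,s)$. Replace $h_8$ by $h_8+\varphi_t$, where
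$$\varphi_t(p)=t_1p_1^2+t_2p_1p_2+f(s)p_2^2 .$$
From now on $\ell$, $D$ and $E$ depend on $t$ accordingly. Define
$$F_a=q_2-m_aq_1-h_a(p),\qquad X_a=\{F_a=0\},\qquad X=X_1\cup\dots\cup X_8 .$$
Then $T=\{p=q=0\}$ and $Z=\{t\in T:\varphi_t=0\}$.

On $X_a\cap X_b$ we have $q_2-\mu q_1=\ell_{ab}(\mu)(p)$ for every $\mu$. Also, $D_{abc}$ is a linear combination of $F_a,F_b,F_c$ with nonzero constant coefficients.

A nondegenerate form in $H$ has zero lines $p_2=\pm\omega p_1$ with $\omega\ne0$, and nonproportional forms in $H$ share no zero line. So for small $t$, the zero lines $p_2=\omega_i(t)p_1$ of all the $D_{abc}$ are simple and distinct. It follows that off $T$ at most three of the $X_a$ meet at a point, and that they cross normally.

For three normally crossing branches, the general discriminant consists of three smooth branches meeting pairwise transversally along one common submanifold. The next discriminant is smooth, so $\operatorname{dt}=2$. Hence $\operatorname{dt}\le2$ on $X\setminus T$.

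### 6.2. Lipschitz triviality

Let $\tau$ be a coordinate field on $T$. We extend it to a Lipschitz field $v=(v_p,v_q,\tau)$ tangent to all the $X_a$.

Using cutoff functions homogeneous of degree $0$, choose a Lipschitz $v_p(p,t)$ that is positively homogeneous of degree one in $p$ and equals $(0,(\tau\omega_i)p_1)$ on a conical neighbourhood of the $i$-th zero line.

Near any point with $(p,q)\ne0$ there is a Lipschitz choice of $v_q$ that makes $v$ tangent to all the $X_a$:

- If at most two $X_a$ pass through the point, solve the linear equations $vF_a=0$ for $v_q$.
- If $X_a,X_b,X_c$ pass through it, then $p\neq0$, and nearby $vD_{abc}=gD_{abc}$ with $g$ holomorphic and independent of $v_q$. Solve $vF_a=gF_a$ and $vF_b=gF_b$. Then $vF_c=gF_c$ as well.

Tangency is an affine condition on $v_q$. So we can patch these solutions by a partition of unity on $\{|p|^4+|q|^2=1\}$, for small $t$. Extend by
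$$v_q(rp,r^2q,t)=r^2v_q(p,q,t)\qquad(r\ge0).$$
Tangency is preserved, because the $F_a$ are weighted homogeneous. Near $0$, the map $v_q$ is continuous and has bounded local Lipschitz constants off $T$, so it is Lipschitz.

Thus $L(X,T)=T_0T$, and the flow construction of Section 5 applies.

### 6.3. The discriminants

Fix $t^0\in T$ near $0$. If $t^0\in Z$, let $\mu\notin\{m_1,\dots,m_8\}$ be any value allowed by Lemma 8. For other $t^0$, take $\mu$ near one fixed such value. Zero lines that are simple and distinct for $t=0$ then remain so.

*First projection.* Take any projection $\pi$ at $t^0$ whose direction has $q$-component $(1,\mu)$. Identify its target with the transversal $\{q_1=0\}$. Then
$$\pi(p,q,t)=\bigl(p+O(q_1),\ q_2-\tilde\mu q_1,\ t+O(q_1)\bigr),$$
where $\tilde\mu$ is holomorphic and equals $\mu$ at $t^0$. Write $\mu(t)=\tilde\mu|_T$.

Each $X_a$ is transversal to the fibres. So the discriminant $\Delta^1$ is the union of the sets $\pi(X_a\cap X_b)$. Since $q=O(|p|^2)$ on $X_a\cap X_b$, these are graphs
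$$q_2=f_{ab}(p,t)=\ell_{ab}(\mu(t))(p)+O(|p|^3).$$

*Second projection.* Take any projection with direction transversal to $\{q_2=0\}$, and identify its target with $\{q=0\}$. In the adapted coordinates, the graphs have the same quadratic parts. The discriminant $\Delta^2$ is the union of the sets $\{f_{ab}=f_{cd}\}$ over distinct pairs $ab$ and $cd$. The three such sets arising from one triple coincide, since each is the image of $X_a\cap X_b\cap X_c$.

By the Morse lemma with parameters, each of these sets consists of two smooth branches
$$p_2=\omega(t)p_1+O(p_1^2)$$
containing $T$. The slopes $\omega(t)$ are those of the zero lines of $D_{abc}$ or of $E_{ab|cd}(\mu(t))$.

*Third projection.* Take any projection transversal to all these branches. It maps each branch isomorphically onto the target. Its discriminant $\Delta^3$ is the image of their pairwise intersections. Two branches with different slopes at $t^0$ meet exactly in $T$.

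By Lemma 8, slopes can coincide only for the two forms in (11), which now satisfy
$$E_{56|78}(\mu(t))=2E_{12|34}(\mu(t))-\frac{\mu(t)-m_7}{m_8-m_7}\,\varphi_t .$$
Let $\pm\omega(t)$ be the slopes of $E_{12|34}(\mu(t))$. The corresponding slopes of $E_{56|78}(\mu(t))$ differ from them by a unit times
$$b_\pm(t)=\varphi_t(1,\pm\omega(t))=t_1\pm\omega(t)t_2+\omega(t)^2f(s).$$

Suppose first that $t^0\notin Z$. Then $\varphi_{t^0}\ne0$, and $\omega(t^0)$ is a nonconstant function of $\mu$. So $b_\pm(t^0)\ne0$ for all $\mu$ in a nonempty open set, and we may take $\pi$ general with such a $\mu$. All slopes are then distinct, and $\Delta^3$ is the smooth image of $T$. Hence $\operatorname{dt}(X,t^0)=3$.

Suppose next that $t^0\in Z$. For each sign, the two branches with equal slope meet in $T$ and in one further hypersurface of either branch, given by $b_\pm(t)+O(p_1)=0$. At $t^0$ the differentials
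$$db_\pm=dt_1\pm\omega\,dt_2+\omega^2df$$
are linearly independent on $T$. So $\Delta^3$ consists of three normally crossing branches, one of which is the image of $T$. Hence $\operatorname{dt}(X,t^0)=3+2=5$. This proves part 2.

Finally, at $t^0=0$ the conditions imposed on the three directions are Zariski open and invariant under $T_0T$. So dense equisingularity of $X$ along $T$ would pass to one of these hypersurfaces $\Delta^3$. But $\Delta^3$ is singular, and the image of $T$ has codimension one in its ambient space. A projection immersive on that image maps it onto the whole target, and hence not into a discriminant. Thus $X$ is not densely equisingular along $T$, which completes part 1. ∎

## References

- [BH] D. Bradley-Williams, I. Halupczok, *Riso-stratifications and a tree invariant*, arXiv:2206.03438.
- [FS] C. Fefferman, P. Shvartsman, *Sharp finiteness principles for Lipschitz selections*, Geom. Funct. Anal. 28 (2018).
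- [GR] E. García Ramírez, *Non-archimedean stratifications in power bounded T-convex fields*, arXiv preprint, 2017.
- [H] I. Halupczok, *Non-Archimedean Whitney stratifications*, Proc. London Math. Soc. 109 (2014).
- [HY] I. Halupczok, Y. Yin, *Lipschitz stratifications in power-bounded o-minimal fields*, J. Eur. Math. Soc. 20 (2018).
- [L] J. Lipman, *Equisingularity and simultaneous resolution of singularities*, in Resolution of Singularities, Progr. Math. 181 (2000); arXiv:math/9802010.
- [M] T. Mostowski, *Lipschitz equisingularity*, Dissertationes Math. 243 (1985).
- [NP] W. Neumann, A. Pichon, *Lipschitz geometry of complex surfaces: analytic invariants and equisingularity*, arXiv:1211.4897.
- [PP1] A. Parusiński, L. Păunescu, *Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity*, Adv. Math. 309 (2017).
- [PP2] A. Parusiński, L. Păunescu, *Lipschitz stratification of complex hypersurfaces in codimension 2*, J. Eur. Math. Soc. 25 (2023), 1743–1781.
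- [PP3] A. Parusiński, L. Păunescu, *Zariski's dimensionality type of singularities. Case of dimensionality type 2*, J. Algebraic Geom. 33 (2024), 117–142.
- [PP4] A. Parusiński, L. Păunescu, *Zariski equisingularity of surface singularities in $\mathbb C^3$ by a local invariant*, arXiv:2602.15192.
- [PT] F. Pham, B. Teissier, *Lipschitz fractions of a complex analytic algebra and Zariski saturation* (1969), in Lecture Notes in Math. 2280 (2020).
- [S] J.-P. Speder, *Équisingularité et conditions de Whitney*, Amer. J. Math. 97 (1975).
- [V] A. N. Varchenko, *Theorems on the topological equisingularity of families of algebraic varieties and families of polynomial mappings*, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972).
- [W] H. Whitney, *Local properties of analytic varieties*, in Differential and Combinatorial Topology, Princeton, 1965.
- [Z] O. Zariski, *Foundations of a general theory of equisingularity on r-dimensional algebroid and algebraic varieties, of embedding dimension r+1*, Amer. J. Math. 101 (1979).
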